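# Brownian scaling limit of the four-dimensional Eulerian walker

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the rotor walk, or Eulerian walker, on $\mathbb Z^4$ converges to Brownian motion when started from its stationary spanning-tree environment. This holds for every cyclic order of the rotors, and the limiting covariance is that of simple random walk. The walk is deterministic given its initial arrows, and no noise or martingale hypothesis is used. We also prove that it stays uniformly close to a branch of the uniform spanning tree, and that $n$ steps lay down asymptotically $\alpha n(\log n)^{-1/3}$ edges of this branch. Here $\alpha$ is the escape constant of four-dimensional loop-erased random walk.

*2020 Mathematics Subject Classification.* Primary 60F17, 60K35; Secondary 60G50.

*Keywords.* Rotor walk, uniform spanning tree, loop-erased random walk, capacity, invariance principle.

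## 1 Introduction

### 1.1 Motivation and background

The subject of this paper is the large-scale motion of the rotor walk on $\mathbb Z^4$. Every vertex carries an arrow. The walker turns the arrow at its position to the next direction in a fixed cyclic order, and then follows it. Priezzhev, Dhar, Dhar and Krishnamurthy [PDDK96] proposed this *Eulerian walker* as a model of self-organized criticality. On a finite graph it arranges the arrows into a spanning tree directed towards itself and then repeats an Euler tour [HLMPPW08]. Povolotsky, Priezzhev and Shcherbakov [PPS98] found, non-rigorously, an ordinary diffusion law in this critical state.

Chan, Greco, Levine and Li [CGLL21] identified the corresponding stationary environment on infinite Cayley graphs. They proved an invariance principle when the arrows are updated at random so that the walker is a martingale, a hypothesis that excludes the rotor walk. A randomized rotor walk on $\mathbb Z$ was treated in [HLS18]. For the spanning forest directed towards infinity, Chan [Cha19, Cha21] proved transience and showed that the expected number of visits to a vertex is the Green function. Such first-moment results leave open how far the walker typically travels. The answer depends on the environment: with independent arrows on $\mathbb Z^2$, the range has exponent $2/3$ [BP26]. We know of no earlier central limit theorem for the rotor walk on $\mathbb Z^4$.

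Four is the critical dimension for the uniform spanning tree (UST) and for loop-erased random walk (LERW). In the stationary state, the loop-erasure of the walker's past is a LERW, which is Brownian on large scales [Law91]. However, only a fraction of order $(\log n)^{-1/3}$ of the last $n$ steps survive the erasure. The ergodic theorem therefore says nothing about the speed at which this path is laid down.

We determine the speed using the main idea of Liu's work on the local limit of the four-dimensional UST [Liu26]. There, local escape probabilities along a LERW are shown to add up to its capacity, which becomes the rate at which long branches attach to it. Mass transport then bounds the law seen from a sampled vertex by a stationary law. We show that long branches touching the ray force the walker through special states, from which its occupation time has an explicit mean bound. This requires a quantitative version of Liu's local-to-global replacement, restricted to directions prescribed by the rotors.

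### 1.2 Model and main result

Let $\mathcal E$ be the set of the eight unit vectors of $\mathbb Z^4$, and fix a cyclic permutation $\mathfrak m$ of $\mathcal E$. A rotor configuration $\rho:\mathbb Z^4\to\mathcal E$ places an arrow from each $x$ to $x+\rho(x)$. The rotor walk starts at $X_0=0$ and evolves by
$$\rho_{t+1}(X_t)=\mathfrak m(\rho_t(X_t)),\qquad X_{t+1}=X_t+\rho_{t+1}(X_t),$$
with all other arrows unchanged.

*The stationary environment.* The UST of $\mathbb Z^4$ is connected and one-ended [Pem91, BLPS01]. Direct it towards $0$, add an independent uniform arrow at $0$, and let $\mathbb P$ be the law of the resulting configuration $\rho_0$. By [CGLL21, Theorem 1.1], the configuration seen from the walker is stationary under $\mathbb P$. The dynamics is invertible (Section 2.4), so $X_t$ is defined for all $t\in\mathbb Z$.

The *ray* $\gamma=(\gamma_0=0,\gamma_1,\dots)$ is the unique infinite path from $0$ in the tree. It is an infinite LERW, and its arrows point towards $0$. Put $L_n=(\log n)^{1/3}$. For an independent simple random walk $W$ from $0$, Lawler, Sun and Wu [LSW19] proved that
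$$\mathbb P(W[1,n]\cap\gamma=\varnothing)\sim\alpha/L_n \tag{1.1}$$
for a constant $\alpha\in(0,\infty)$. We use the normalization of [Liu26, Section 2.2].

**Theorem 1.1 (Invariance principle).** *For every cyclic order $\mathfrak m$, under $\mathbb P$,*
$$\big(n^{-1/2}X_{\lfloor nt\rfloor}\big)_{t\ge0}\Longrightarrow(B_t)_{t\ge0}$$
*locally uniformly, where $B$ is Brownian motion with covariance $I_4/4$.*

The limit comes from the ray. Let $H_n$ be the number of arrows of $\gamma$ that the walker traversed between times $-n$ and $0$.

**Theorem 1.2 (Clock and shadowing).** *As $n\to\infty$,*
$$\frac{L_nH_n}{\alpha n}\to1\ \text{ in }L^1,\qquad n^{-1/2}\max_{0\le t\le n}|X_{-t}-\gamma_{H_t}|\to0\ \text{ in probability}.$$

**Remark 1.3.** (a) All the randomness is in $\rho_0$, so there is no quenched version of Theorem 1.1.

(b) A cyclic order breaks the symmetry of the lattice, but the limit is isotropic and does not depend on $\mathfrak m$.

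(c) We treat only the stationary environment. The proof does not apply to independent initial arrows. It also does not apply in dimension three, where the loop-erasure is not Brownian.

*Choice of scales.* A LERW with $\alpha n/L_n$ edges has spatial size $\sqrt n$. The logarithms in the clock and in the shape of the ray therefore cancel, and Theorem 1.1 has no logarithmic correction.

### 1.3 Proof strategy

Let $N_K$ be the time elapsed since the walker's last visit to $\gamma_K$. Thus $N$ and $H$ are inverse to each other.

*Step 1: the mean of $H$.* Each step of the walk is eventually erased as part of a cycle. Stationarity and (1.1) give $\mathbb EH_n\sim\alpha n/L_n$. A mean alone does not exclude a mixture of fast and very slow stretches.

*Step 2: occupation on long cycles.* Suppose the arrows lead from the walker around a long cycle. For such states, mass transport bounds the mean of $N_K$, after a truncation. These states have probability only of order $1/L_K$.

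*Step 3: escapes from the ray.* At about $j/L_j^2$ of the first $j$ ray vertices, the previous arrow points onto a long branch that avoids the nearby ray. At each of them the walker was in a state as in Step 2. This count is a property of the tree at time $0$, so it is available however slowly the walker has moved.

*Step 4: a rough bound.* Combining Steps 2 and 3 across scales gives $N_K\le K\exp((\log\log K)^7)$.

*Step 5: the sharp bound.* At a scale chosen by pigeonhole, almost all of $N_K$ is spent on cycles that are determined locally along the distant ray. These are nearly independent of the conditioning in Step 2. We obtain an upper bound for the truncated mean of $N_K$ that matches Step 1. Two matching mean bounds for inverse functions force concentration.

*Step 6: the Brownian limit.* Erased excursions are too short to be visible on the diffusive scale, so the invariance principle for LERW applies.

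### 1.4 Organization of the paper

Section 2 contains the estimates on LERW and the UST, together with Step 1. Section 3 counts the escapes (Proposition 3.1). Section 4 proves the occupation bounds (Propositions 4.1 and 4.3). Section 5 proves convergence of the clock (Proposition 5.1) and deduces both theorems.

## 2 Preliminaries

### 2.1 Notation

Positive constants $c,C$ may change from line to line. Large times and indices are rounded to integers without comment. The letters $S,W,W'$ denote independent simple random walks, with $S_0=0$. We identify a path segment with its vertex set, write $\operatorname{LE}$ for chronological loop-erasure, and put $\gamma(a,b)=\{\gamma_i:a<i<b\}$.

Let $G$ be the Green function. For finite $A$, let $e_A(x)$ be the probability that a walk from $x\in A$ never returns to $A$. Put $\operatorname{cap}(A)=e_A(A)=\sum_{x\in A}e_A(x)$. The probability of hitting $A$ from $x$ is $h_A(x)=\sum_zG(x,z)e_A(z)$. For any starting point,
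$$\mathbb P(W[t,\infty)\cap A\ne\varnothing)\le C\operatorname{cap}(A)/t, \tag{2.1}$$
where $\operatorname{cap}(A)\le|A|$ and $\operatorname{cap}B(x,r)\le Cr^2$. We freely use the Gaussian maximal inequality. We also use that the number of visits to a ball of radius $r$ exceeds $s$ with probability at most $Ce^{-cs/r^2}$.

The mutual energy $\mathcal I(A,A')=\sum_ze_A(z)h_{A'}(z)$ is symmetric and at most $|A|\wedge|A'|$. It is increasing and subadditive in each argument. For $A\subset A'$ we have $\mathcal I(A',A)=\operatorname{cap}(A)$, and hence
$$\operatorname{cap}(A)-e_{A'}(A)=\sum_{z\in A'\setminus A}e_{A'}(z)h_A(z)\le\mathcal I(A'\setminus A,A). \tag{2.2}$$

### 2.2 Loop-erased random walk

Realize $\gamma=\operatorname{LE}(S)$. Then $\gamma_i=S_{\sigma_i}$, where $\sigma_0=0$ and $\sigma_{i+1}-1$ is the last visit to $\gamma_i$. Put $\nu_m=\max\{i:\sigma_i\le m\}$, so that $\gamma[0,\nu_m]\subset\operatorname{LE}(S[0,m])$. A time $v$ is a *cut time* if $S[0,v]\cap S[v+1,\infty)=\varnothing$. Loop-erasure acts separately on the two sides of a cut time.

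We quote the following results.

**(F1)** [Liu26, Lemma 2.3] For each $\varepsilon>0$, the ratios $\alpha\sigma_m/(mL_m)$ and $L_m\nu_m/(\alpha m)$ lie within $\varepsilon$ of $1$, except with probability $C_\varepsilon(\log\log m)/L_m^2$.

**(F2)** [Liu26, Corollary 3.3] $L_n^2\operatorname{cap}(\gamma[0,n])/n$ converges in probability to a constant $\kappa>0$.

**(F3)** [Law91, Lemma 7.7.4] The interval $[m/2,m]$ contains a cut time, except with probability $C\log\log m/\log m$.

**(F4)** [ASS18, Corollary 1.4] $\mathbb E\operatorname{cap}(S[0,m])\le Cm/\log m$.

**(F5)** [Law91, Section 7.2] Up to translation, $\operatorname{LE}(S[0,m])$ and its reversal have the same law.

The first part of the next lemma is an $L^{3/2}$ version of [Liu26, Lemma 2.2].

**Lemma 2.1 (Long-range intersections).** *For all $x\in\mathbb Z^4$ and $2\le a\le b/2$,*
$$\|h_{S[a,b]}(x)\|_{3/2}\le C\frac{\log(b/a)}{\log a}. \tag{2.3}$$
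*For fixed $p$, any interval in $[0,m]$ of length at least $m/\log^pm$ contains a cut time, except with probability $C_p\log\log m/\log m$.*

*Proof.* Split $S[0,t]$ into $\log^2t$ independent blocks. Subadditivity of capacity and (F4) give $\|\operatorname{cap}(S[0,t])\|_2\le Ct/\log t$. The set $A=S[t,2t]-S_t$ is independent of $S_t$, and
$$h_{S[t,2t]}(x)=\sum_{z}e_A(z)G(x,S_t+z).$$
The heat-kernel bound gives $\sup_y\|G(y,S_t)\|_{3/2}\le C/t$. By Minkowski's inequality, $\|h_{S[t,2t]}(x)\|_{3/2}\le C/\log t$. Summing over dyadic $t$ proves (2.3).

For an interval $[t,t+u]$, apply (F3) to the walk restarted at time $t$. The resulting time in $[t+u/2,t+u]$ is a cut time of $S$ unless $S[t+u/2,\infty)$ meets $S[0,t]$. The reversal of $S[0,t]$ is an independent walk. Use (2.1) for its first $u/\log^2m$ steps and (2.3) for the rest. ∎

The proof of the next bound conditions on the loop-erasure, as in [Hut20, HH24].

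**Lemma 2.2 (Displacement).** *For $k\ge2$ and $r>0$,*
$$\mathbb P(\operatorname{diam}\gamma[0,k]\ge r)\le C\exp\big(-cr^2/(k\log k)\big).$$

*Proof.* Given $\gamma$, the loop erased at $\gamma_i$ has duration $t\ge1$ with probability at most $\mathbb P(S_t=0)\le Ct^{-2}$. With conditional probability $3/4$, none of the first $k$ loops is longer than $Ck$. The total duration of the shorter loops has conditional mean at most $Ck\log k$. Hence $\mathbb P(\sigma_k\le C'k\log k\mid\gamma)\ge1/2$ for a constant $C'$. The probability in the lemma is therefore at most $2\mathbb P(\operatorname{diam}S[0,C'k\log k]\ge r)$. ∎

### 2.3 The spanning tree

Given $S$, the arrows at vertices outside $\gamma$ are generated by Wilson's algorithm with root set $\gamma$ [Wil96, BLPS01].

Condition on the tree paths from finitely many vertices to infinity, and delete their edges. The component of a vertex $u$ on these paths is its *bush*. It is stochastically dominated by the tree of $u$ in the $u$-wired forest [Hut20, Lemma 2.1]. That tree has radius at least $r$ with probability at most $r^{-2}(\log r)^{1+o(1)}$ [HS23, Theorem 1.6]. Thus, conditionally on the paths,
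$$\mathbb P(\text{the bush of }u\text{ leaves }B(u,r))\le Cr^{-2}\log^2r. \tag{2.4}$$

Let $\mu(U,O)$ be the random-walk loop measure of the loops that meet both $U$ and $O$. If $R\ge2r$, then [CS16, Lemma 2.7] gives
$$\mu\big(B(0,r),B(0,R)^c\big)\le C(r/R)^2. \tag{2.5}$$

**Lemma 2.3 (Adding roots).** *Let $U,O$ be disjoint finite sets. Run Wilson's algorithm with any root set disjoint from $U$. Adding $O$ to the root set changes the law of the arrows in $U$ by at most $\mu(U,O)$ in total variation.*

*Proof.* By exhaustion, we may assume that the set $\Omega$ of non-root vertices is finite. Let $P$ be the transition matrix of the walk. For a choice $a$ of arrows on $U$, let $P^a$ be the matrix that follows these arrows on $U$ and equals $P$ elsewhere. By the matrix-tree theorem, $a$ has probability
$$8^{-|U|}\det(I-P^a)_\Omega/\det(I-P)_\Omega.$$
A nonzero determinant of this form equals $e^{-M}$, where $M$ is the total mass of loops in $\Omega$ for the corresponding matrix. Divide by the same expression for $\Omega\setminus O$. Loops avoiding $O$ cancel. Loops avoiding $U$ also cancel, since they have equal mass under $P$ and $P^a$. The remaining $P^a$-loops only decrease the ratio, which is therefore at most $e^{\mu(U,O)}$. ∎

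### 2.4 The stationary walk and its erased cycles

A *state* $\omega$ is a rotor configuration whose arrows away from $0$ form a one-ended spanning tree directed towards $0$. The arrows lead from $0$ back to the ray, first meeting it at a vertex $\gamma_D$, and then follow it to $0$. This is the only cycle of $\omega$. Let $\ell$ be its length, so that $0\le D<\ell$.

Let $T$ turn the arrow at $0$. Let $V$ translate the configuration so that the head of this arrow becomes the origin. Both maps are bijections of the set of states. Indeed, $V$ moves the origin around the cycle, and $D\circ V=D+1\pmod\ell$. One step of the walk is $\Theta=V\circ T$, and we write $\omega_t=\Theta^t\omega$.

Since $\Theta$ and $T$ preserve $\mathbb P$, so does $V$. Consequently, for $F\ge0$,
$$\mathbb E[F;D\ge d]=\mathbb E\Big[\mathbf 1_{\{D=0\}}\sum_{i=d}^{\ell-1}F\circ V^i\Big]. \tag{2.6}$$
In particular, $\mathbb E[\ell;D=0]=1$.

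**Lemma 2.4 (Long cycles).** *Let $\mathcal A_k$ be the event that the arrows lead from $0$ out of $B(0,\sqrt k)$ without returning to $\gamma$ inside this ball. Fix $p$. The events $\{D\ge k'\}$, $\{\ell\ge k'\}$ and $\mathcal A_{k'}$, with $k\le k'\le k\log^pk$, all have probability $(1+o(1))\alpha/L_k$. The symmetric difference of any two of them has probability at most $C_p(\log k)^{-4/3}\log\log k$.*

*Proof.* Put $\lambda=\log k$. Generate the path from $0$ with a walk $W$, stopped at its first positive hitting time $\tau$ of $\gamma$. Let $k_-=k\lambda^{-3}$ and $k_+=k\lambda^{p+3}$. By (2.1) and the maximal inequality, outside an event of probability $C\lambda^{-3}$:

- on $\{\tau\le k_-\}$, the walk stays in $B(0,\sqrt k)$ and avoids $S[k/2,\infty)$ until time $\tau$, so all the events fail;
- on $\{\tau>k_+\}$, the vertex $W_\tau$ lies outside $\gamma[0,k\lambda^p]\cup B(0,\sqrt{k\lambda^p})$, so all the events hold.

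In view of (1.1), it remains to bound $\mathbb P(k_-<\tau\le k_+)$.

Put $t_i=k_-\lambda^{2i-8}$ for $i=1,2,3$, and let $E$ be the event that $W[1,t_1]$ avoids $\operatorname{LE}(S[0,t_3])$. The events $E$ and $\{\tau>t_1\}$ agree unless $W[0,t_1]$ meets $S[t_2,\infty)$ or $S[0,t_2]$ meets $S[t_3,\infty)$. These exceptions have probability $O(\lambda^{-2})$, so $\mathbb P(E)\le C\lambda^{-1/3}$.

Condition on $W[0,t_1]$ and $S[0,t_3]$. Then $W[k_-,k_+]$ meets $S[0,t_3]$ with probability $O(\lambda^{-2})$ by (2.1). It meets $S[t_3,\infty)$ with probability $O(\lambda^{-1}\log\lambda)$ by (2.3). Multiplying by $\mathbb P(E)$ completes the proof. ∎

For $i\ge1$, let $\mathfrak B_i$ be the finite set of vertices whose path to $0$ avoids $\gamma_i$. Part (a) below is the Euler-tour property of [HLMPPW08].

**Lemma 2.5 (The past of the walk).** *The following hold for every state.*

*(a) No directed edge is traversed twice.*

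*(b) Each $\gamma_i$, $i\ge1$, has a last visit $-N_i<0$ before time $0$. We have $X_t\in\mathfrak B_i$ for $-N_i<t\le0$, and $N_i\le8|\mathfrak B_i|$. The ray at time $-N_i$ is $\gamma[i,\infty)$.*

*Proof.* (a) By shifting time, it suffices to consider the walk from time $0$ up to a first repeated edge. The tail of that edge has been visited nine times, so it is $0$, and all eight edges into $0$ have been used. If the edge $\gamma_i\to\gamma_{i-1}$ has been used, then $\gamma_i$ has been left eight times, because its initial direction comes last. So all edges into $\gamma_i$ have been used. By induction, infinitely many edges have been used, which is impossible.

(b) Arrows at visited vertices record last exits. They therefore lead from $X_t$ to $0$ through vertices visited during $[t,0]$. If $\gamma_i$ is not among these vertices, then $X_t\in\mathfrak B_i$. By (a), each vertex is visited at most eight times, which gives the bound on $N_i$. The arrows of $\gamma[i+1,\infty)$ do not change after time $-N_i$, which gives the last claim. ∎

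With $N_0=0$, we have $H_m=\max\{i:N_i\le m\}$ and $N_{i+K}=N_i+N_K(\omega_{-N_i})$.

Let $\gamma^t$ be the ray at time $t$, so that $\gamma^t_0=X_t$. It evolves by loop-erasure. If $X_t\notin\gamma^{t-1}$, then step $t$ (from $X_{t-1}$ to $X_t$) is added to the ray. Otherwise $D(\omega_t)=0$, and the cycle of $\omega_t$ is *erased at time $t$*. We regard an erased cycle as a set of steps.

By stationarity and (2.6), step $0$ belongs to an erased cycle of length at least $k$ with probability
$$\mathbb E[\ell;D=0,\ \ell\ge k]=\mathbb P(\ell\ge k). \tag{2.7}$$
In particular, almost surely every step is erased. The *lifetime* of a step is the time from the step to its erasure.

**Lemma 2.6 (Confinement).** *Except with probability $C(\log K)^{-4}$, we have $\mathfrak B_K\subset B(0,\sqrt K\log^3K)$, and every cycle erased during $(-N_K,0]$ has length less than $K\log^8K$.*

*Proof.* The set $\mathfrak B_K$ is the union of the bushes of $\gamma_0,\dots,\gamma_{K-1}$. Lemma 2.2 and (2.4) give the first assertion, and then $N_K\le K^3$ for large $K$. A longer erased cycle would give a time $t\in[-K^3,0]$ at which the first $K\log^8K$ vertices of $\gamma^t$ lie within $2\sqrt K\log^3K$ of $X_t$. For each $t$ this has probability at most $Ce^{-c\log^2K}$, since $\gamma^t-X_t$ is a LERW. ∎

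The next proof limits the returns of the walker through the finite pieces of the tree. A similar use of one-endedness appears in [Cha21].

**Lemma 2.7 (Lifetimes).** *Let $\mathsf t$ be the lifetime of step $0$, and let $\mathsf l$ be the length of its cycle. For fixed $p\ge1$,*
$$\mathbb P(\mathsf t\ge t,\ \mathsf l<t\log^pt)\le C_p(\log t)^{-4/3}\log\log t. \tag{2.8}$$
*Moreover, $\mathbb EH_n\sim\alpha n/L_n$.*

*Proof.* Put $\lambda=\log t$, $k=t\lambda^{-12}$ and $r=\sqrt t\lambda^{-3}$. By (2.7) and Lemma 2.4, it suffices for (2.8) to show that $\mathbb P(\mathsf t\ge t,\mathsf l<k)\le C\lambda^{-4}$.

Call a step *confined* if its lifetime is at least $t$ and the walker stays within distance $r$ of its head for the next $t$ time units. The confined steps made during $(-t,0]$ have distinct heads in $\gamma\cap B(0,2r)$. This set has mean size at most $Cr^2$. Hence step $0$ is confined with probability at most $Cr^2/t=C\lambda^{-6}$.

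Suppose instead that, during the life of a step, the walker visits a vertex $x$ at distance greater than $r$ from its head. At the erasure time, the arrows lead from $x$ to the walker through vertices visited during this life. These avoid the surviving ray, apart from the walker's position. Thus $x$ lies in the bush of a vertex of the erased cycle. Either the cycle has diameter at least $r/2$, or one of its bushes has radius at least $r/2$. Just before its erasure, the cycle's vertices form an initial segment of the ray. By stationarity, Lemma 2.2 and (2.4), step $0$ is of this kind and has $\mathsf l<k$ with probability at most
$$k\,\mathbb P(\operatorname{diam}\gamma[0,k]\ge r/2)+\mathbb E[\ell;D=0]\cdot Ckr^{-2}\lambda^2\le C\lambda^{-4}.$$
This proves (2.8).

Each cycle has at most $t$ steps of lifetime less than $t$. Therefore
$$\mathbb P(\mathsf t<t,\ \mathsf l\ge t\lambda)\le t\,\mathbb P(D=0,\ \ell\ge t\lambda)\le1/\lambda.$$
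Together with (2.7), (2.8) and Lemma 2.4, this gives $\mathbb P(\mathsf t\ge t)\sim\alpha/L_t$. Finally, $\mathbb EH_n=\sum_{t=1}^n\mathbb P(\mathsf t\ge t)$. ∎

## 3 The local escape measure in prescribed directions

Just before the last departure from $\gamma_i$, the arrow there pointed to
$$y_i=\gamma_i+\mathfrak m^{-1}(\gamma_{i-1}-\gamma_i).$$
Let $\mathcal L(j,d)$ be the set of $i\in[1,j]$ for which the path of arrows from $y_i$ first meets $\gamma$ in $\gamma[d,\infty)$. We call these indices *escapes*.

**Proposition 3.1 (Number of escapes).** *For all large $j$ and all $\varepsilon\in(0,1]$,*
$$\mathbb P\big(|\mathcal L(j,j^{1+\varepsilon})|<cj(\log j)^{-2/3}\big)\le C\varepsilon^{4/3}+C(\log j)^{-1/3}.$$

The exponent $4/3>1$ is what allows the errors to be summed over scales in Section 5.2.

Throughout this section, $\lambda=\log j$ and
$$m=\frac{jL_j}{2\alpha},\quad w=m\lambda^{-8},\quad w_1=m\lambda^{-5},\quad m_1=m\lambda^6,\quad m_2=j^{1+\varepsilon}\lambda^8,\quad R=\lambda\sqrt m.$$
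Thus $m/\lambda\asymp j\lambda^{-2/3}$. Put $\Gamma_k=\gamma[0,\nu_{m_k}]$ for $k=1,2$.

Divide $[0,m]$ into blocks of $w$ steps. Let $S_b=S[(b-1)w,bw]$, and let $A_b\subset S_b$ consist of the $\gamma_i$ with $(b-1)w<\sigma_i\le bw$. Sums over $i$ run over $1\le i\le\nu_m$. For a walk $W^i$ from $y_i$, let $E_i$ be the event that $W^i[0,w_1]$ avoids the set $A_b$ containing $\gamma_i$. Write $\mathbb P_S$ for probability given $S$, and put $p_i=\mathbb P_S(E_i)$.

### 3.1 From local escape to global escape

**Lemma 3.2.** *There is an event $\mathcal G$, determined by $S$ and of probability at least $1-C\lambda^{-1/3}$, on which:*

1. *$\nu_m\le j$ and $\nu_{m_2}\ge j^{1+\varepsilon}$;*
2. *$S[0,m]\subset B(0,R/2)$, $S[m_1,\infty)\cap B(0,2R)=\varnothing$ and $S[0,m_2]\subset B(0,\lambda\sqrt{m_2})$;*
3. *$w_1\sum_{i,i'}G(y_i,y_{i'})\le m^2\lambda^{-3}$;*
4. *$\sum_ip_i\le Cm/\lambda$;*
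5. *$\sum_i\mathbb P_S(E_i,\ W^i\text{ hits }\Gamma_1)\le m\lambda^{-3/2}$;*
6. *$\sum_i\mathbb P_S(W^i\text{ never hits }\Gamma_1)\ge c_1m/\lambda$, for a constant $c_1>0$.*

*Proof.* Item 1 follows from (F1), and item 2 from (2.1) and the maximal inequality. Item 3 follows from Markov's inequality and $\mathbb E\sum_{s,t\le m}G(S_s,S_t)\le Cm\lambda$.

By (2.1), the probability that $W^i$ hits its set $A_b$ after time $w_1$ is at most $C\lambda^{-3}$. Therefore
$$\sum_ip_i\le8\sum_b\operatorname{cap}(S_b)+Cm\lambda^{-3}.$$
The capacities are independent and at most $w+1$. Item 4 follows from (F4) and Chebyshev's inequality.

*The loss from the rest of the ray.* Put $\Delta=\sum_b(\operatorname{cap}(A_b)-e_{\Gamma_1}(A_b))$. The sum in item 5 is at most $8\Delta+Cm\lambda^{-3}$. By (2.2) and monotonicity, the $b$th term of $\Delta$ is at most
$$\mathcal I(S_b,S[0,(b-1)w])+\mathcal I(S_b,S[bw,m_1]).$$
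Given the increments of $S_b$, the future and the reversed past are simple random walks from its endpoints. Their first $w\lambda^{-2}$ steps contribute at most $Cw\lambda^{-2}$. By (2.3), the rest contributes at most $C\operatorname{cap}(S_b)\lambda^{-1}\log\lambda$ in conditional mean. Thus $\mathbb E\Delta\le Cm\lambda^{-2}\log\lambda$. With the required probability, $\Delta\le m\lambda^{-3/2}/16$, and item 5 holds.

*The prescribed directions.* For a finite simple path $\beta$ and perpendicular $e,e'\in\mathcal E$, put
$$s_{e,e'}(\beta)=\sum_{i:\ \beta_{i-1}-\beta_i=e}\big(1-h_\beta(\beta_i+e')\big).$$
At an interior vertex, a direction leaving $\beta$ is perpendicular to at least one of the two adjacent path edges. Hence the 96 quantities $s_{e,e'}(\beta)$ and $s_{e,e'}(\overleftarrow\beta)$ sum to at least $8(\operatorname{cap}(\beta)-2)$.

For $\beta=\operatorname{LE}(S[0,w])$, these quantities have the same law, by lattice symmetry and (F5). By (F1) and (F2), $\operatorname{cap}(\beta)\ge cw/\lambda$ with probability tending to one. So each quantity exceeds $c_0w/\lambda$ with probability at least $1/100$, for some $c_0>0$.

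Since $\mathfrak m$ is a single cycle, there is an $e$ such that $e'=\mathfrak m^{-1}e$ is perpendicular to $e$. Fix this pair. The paths $\beta_b=\operatorname{LE}(S_b)$ are i.i.d. up to translation. Except with probability $C\lambda^{-8}$, a fraction $1/200$ of them satisfy $s_{e,e'}(\beta_b)\ge c_0w/\lambda$.

Call a block *good* if it has cut times among its first and among its last $w\lambda^{-2}$ steps. By Lemma 2.1, the fraction of blocks that are not good is at most $1/400$, except with probability $C\lambda^{-1}\log\lambda$. In a good block, the paths $A_b$ and $\beta_b$ coincide apart from end pieces of size $Cw\lambda^{-2}$. By (2.2),
$$\sum_{\gamma_i\in A_b}\big(1-h_{A_b}(y_i)\big)\ge s_{e,e'}(\beta_b)-Cw\lambda^{-2}.$$
The sum of the left sides over all blocks is therefore at least $cm/\lambda$. Replacing each $A_b$ by $\Gamma_1$ reduces it by at most $8\Delta$. This proves item 6. ∎

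### 3.2 Insertion of two branches

*Proof of Proposition 3.1.* Let $Z_k$ count the $i\le\nu_m$ whose path from $y_i$ first meets $\gamma$ outside $\Gamma_k$. On $\mathcal G$ we have $|\mathcal L(j,j^{1+\varepsilon})|\ge Z_2$ and $\mathbb E_SZ_1\ge c_1m/\lambda$. We show that $Z_1$ is concentrated and that $Z_1-Z_2$ is small.

For a pair $i,i'$, run Wilson's algorithm first with a walk $W$ from $y_i$, and then with a walk $W'$ from $y_{i'}$. Say that they *merge* if $W'$ meets the first branch before $\gamma$. Without merging, the second branch ends where $W'$ first meets $\gamma$.

Call the pair *close* if $W[0,2w_1]$ meets $W'$ or $W'[0,w_1]$ meets $W$. Since $G$ is superharmonic, this has probability at most $Cw_1G(y_i,y_{i'})$. By item 3, close pairs contribute at most $Cm^2\lambda^{-3}$ to each second moment below.

*Step 1: the variance of $Z_1$.* Suppose that both indices are counted in $Z_1$, although $W'$ first meets $\gamma$ in $\Gamma_1$. Then the walks merge. If the pair is not close, $W'$ satisfies $E_{i'}$ and later hits $\Gamma_1$. This last event is independent of $W$. By item 5,
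$$\operatorname{Var}_S(Z_1)\le m\lambda^{-3/2}\,\mathbb E_SZ_1+Cm^2\lambda^{-3}.$$
On $\mathcal G$, Chebyshev's inequality gives $\mathbb P_S(Z_1<c_1m/(2\lambda))\le C\lambda^{-1/2}$.

*Step 2: the second moment of $Z_1-Z_2$.* Put $\delta=\varepsilon+\lambda^{-1}\log\lambda$ and
$$h^*=\sup_{x\in B(0,R)}h_{S[m_1,m_2]}(x).$$
On $\mathcal G$, item 2 gives $h^*\le Ch_{S[m_1,m_2]}(0)$. Hence $\|h^*\mathbf 1_{\mathcal G}\|_{3/2}\le C\delta$ by (2.3).

Up to an error $Ce^{-c\lambda^2}$, we may assume that both walks stay in $B(0,R)$ until time $w_1$. If $i$ is counted in $Z_1-Z_2$, then $E_i$ holds and $W[w_1,\infty)$ hits $S[m_1,m_2]$. This has probability at most $p_ih^*$. Pairs that do not merge thus contribute at most $p_ip_{i'}(h^*)^2$.

Now suppose that both indices are counted, and that the pair merges and is not close. Then $E_i$ and $E_{i'}$ hold, and $W[w_1,\infty)$ hits $S[m_1,m_2]$. In addition, one of the following occurs:

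- $W'[w_1,\infty)$ meets $W[2w_1,m_2\lambda^4]$;
- $W$ visits $B(0,\lambda\sqrt{m_2})$ after time $m_2\lambda^4$.

Condition on the first $w_1$ steps of both walks. The second alternative has probability at most $C\lambda^{-2}$. By (2.3), the probability of the first, given $W$, has $L^{3/2}$ norm at most $C\delta$. Hölder's inequality bounds its intersection with the hit of $S[m_1,m_2]$ by $C\delta(h^*)^{1/3}$.

Summing over pairs and using item 4, we obtain on $\mathcal G$
$$\mathbb E_S(Z_1-Z_2)^2\le C(m/\lambda)^2\big((h^*)^2+\delta(h^*)^{1/3}+\lambda^{-1}\big).$$
Since $h^*\le1$, the expectation of the last factor over $\mathcal G$ is at most $C(\delta^{4/3}+\lambda^{-1})$. Markov's inequality now bounds the probability that $Z_1-Z_2>c_1m/(4\lambda)$. Together with Step 1, this proves the proposition. ∎

## 4 Occupation by erased cycles

Let $\mathcal C$ be a cycle erased by time $t$. Its *cone at time $t$* is the smallest family of cycles erased by time $t$ that contains $\mathcal C$ and has the following property: it contains every later such cycle sharing a vertex with one of its members. The *base* of the cone is the set of vertices of $\gamma^t$ that lie on its cycles. The time is $0$ unless stated otherwise.

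A cycle is erased at a vertex of the current ray. That vertex either stays on the ray or lies on a later erased cycle. Iterating this observation shows that the base is nonempty. It also shows that the base lies in $\gamma[0,b-1]$ exactly when $\mathcal C$ was erased after time $-N_b$.

For $0\le a<b$, define $\Lambda_{r,s}(a,b)$ as the total length of the cycles erased by time $0$ whose cone

- consists of cycles of length less than $s$,
- has diameter at most $r$, and
- has its base in $\gamma(a,b)$.

This quantity increases with $r$, $s$ and the interval. We allow $r=\infty$.

**Proposition 4.1 (Occupation bounds).** *For every $d$ there is a measure $\theta_d$ on $(0,\infty)$, of total mass at most one, such that the following holds. If $0\le a<b\le d$, $s\le d$ and $r\le r'$, then*
$$\mathbb E[\Lambda_{r,s}(a,b);D\ge d]\le b-a, \tag{4.1}$$
$$\mathbb E[\Lambda_{r',s}(0,b)-\Lambda_{r,s}(a,b);D\ge d]\le a+b\,\theta_d((r,r']). \tag{4.2}$$

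### 4.1 Cycle popping and mass transport

To *pop* a vertex is to apply $\mathfrak m^{-1}$ to its arrow. To pop a directed cycle present in a configuration is to pop each of its vertices. Wilson's lemma [Wil96] says that if one finite sequence of pops removes all cycles avoiding a given root set, then every sequence of such cycle pops uses only cycles from that one. Here a cycle is recorded together with the depths of its arrows in the stacks. The connection with rotor walks is described in [HLMPPW08].

Call the $r$-neighbourhood of $\gamma(a,b)$ the *tube*.

**Lemma 4.2 (Locality).**

*(a) $\Lambda_{r,s}(a,b)$ is a translation-invariant function of the path $\gamma[a,b]$, the intersection of $\gamma$ with the tube, and the arrows at the other vertices of the tube.*

*(b) If $D\ge b$ and $0\le p\le a$, then $\Lambda_{r,s}(a,b)=\Lambda_{r,s}(a-p,b-p)\circ V^{-p}$.*

*(c) Suppose that $D\ge K$, that the set visited during $(-N_K,0]$ has diameter at most $r$, and that all cycles erased in this period are shorter than $s$. Then $N_K=K+\Lambda_{r,s}(0,K)$.*

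*Proof.* (a) Pop each of $\gamma_1,\dots,\gamma_{b-1}$ once. The cycles erased during $(-N_b,0]$ can then be popped in reverse order of erasure. The result agrees with $\rho_{-N_b}$ away from $\gamma_b$, so it has no cycle avoiding $\gamma_b$. By Wilson's lemma, any sequence of cycle pops avoiding $\gamma[b,\infty)$ consists of these erased cycles. Each becomes available precisely when the rest of its cone has been popped.

Call a cycle *admissible* if it lies in the tube, has length less than $s$, and avoids $\gamma\setminus\gamma(a,b)$. Pop the vertices of $\gamma(a,b)$ once, and then pop admissible cycles as long as possible. Admissible cycles avoid $\gamma[0,a]$, so the omitted initial pops make no difference. This procedure therefore produces exactly the erased cycles whose cones are admissible, together with their order at each vertex. It uses only the data listed in (a), and it determines $\Lambda_{r,s}(a,b)$.

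(b) The two procedures start from the same arrows and pop the same ray vertices. The only difference is that the second does not forbid $\gamma[0,p-1]$. The arrows lead from these vertices through $0$ to the forbidden vertex $\gamma_D$, without meeting $\gamma(a,b)$. By induction, no vertex of this path ever lies on an admissible cycle.

(c) The head of the arrow at $0$ is not in $\mathfrak B_K$. By Lemma 2.5, the walker did not leave $0$ during the period, so no cycle erased then contains $0$. All these cycles are therefore counted in $\Lambda_{r,s}(0,K)$. The other $K$ steps are the edges of $\gamma[0,K]$. ∎

*Proof of Proposition 4.1.* Say that an erased cycle of length less than $d$ is *assigned to time $t$* if $t$ is the first time at which its cone contains a cycle of length at least $d$. Its *width* is the diameter of its cone at time $t-1$. Let $\theta_d(I)$ be the probability that step $0$ belongs to an assigned cycle with width in $I$. By stationarity, $\theta_d(I)$ is also the expected total length of the cycles assigned to time $0$ with width in $I$.

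We apply (2.6). Suppose that a cycle of length $\ell>d$ is erased at time $0$. The state $V^{\ell-1}\omega=T\omega_{-1}$ has $D=\ell-1$. For $d\le i<\ell$ and $p=\ell-1-i$, parts (a) and (b) of Lemma 4.2 give
$$\Lambda_{r,s}(a,b)(V^i\omega)=\Lambda_{r,s}(p+a,p+b)(\omega_{-1}).$$
Since $p+b\le\ell-1$, each cycle counted on the right has its base on the cycle erased at time $0$. It is therefore assigned to time $0$. It is counted for at most $b-a$ values of $p$, which proves (4.1).

For (4.2), a cycle of width in $(r,r']$ contributes for at most $b$ values of $p$. A cycle of width at most $r$ contributes only if the smallest index of its base lies in $(p,p+a]$. This leaves at most $a$ values of $p$. ∎

### 4.2 Removing the conditioning

For the rest of the paper, put
$$\lambda=\log n,\qquad q=\alpha/L_n,\qquad Q=\lambda^{10}.$$
For $K\in[ne^{-3\lambda^{5/6}},n]$, define
$$j=KQ^{-10},\quad a=K/Q,\quad r=\sqrt j,\quad s=KQ,\qquad Y_K=\Lambda_{r,s}(a,K+j). \tag{4.3}$$
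We have $\gamma[a/2,\infty)\subset S[a/2,\infty)$. So (2.1) shows that, except with probability $C/Q$,
$$\text{the }r\text{-neighbourhood of }\gamma[a/2,\infty)\text{ avoids }B\big(0,\sqrt K/(2Q)\big). \tag{4.4}$$

**Proposition 4.3 (Distant occupation).** *For large $n$, uniformly in these $K$ and in $u>0$,*
$$\mathbb E[Y_K\wedge u]\le(1+o(1))K/q+u\lambda^{-1/2}.$$

*Proof.* We show that the distant occupation is nearly independent of the event $\mathcal A_j$ of Lemma 2.4. Put
$$t=KQ^{-6},\qquad \gamma'=\operatorname{LE}(S[t,\infty)),\qquad B_1=B(0,\sqrt KQ^{-4}),\qquad B_2=B(S_t,\sqrt KQ^{-2}).$$
Let $\delta=C\lambda^{-1}\log\lambda$. Except with probability $\delta$, the following hold:

- there are cut times in $[t/2,t]$ and in $[t,2t]$;
- $S[t/2,\infty)$ avoids $B_1$;
- $S[0,2t]\subset B(0,\sqrt KQ^{-2}/4)$;
- (4.4) holds.

On this event, $\gamma$ agrees with $\operatorname{LE}(S[0,t])$ inside $B_1$, and with $\gamma'$ outside $B_2$. The indices of $\gamma$ and $\gamma'$ along their common tail differ by at most $2t$.

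Let $Y'$ be the function of Lemma 4.2(a) evaluated on the segment $\gamma'(3a/4,K+j+a/4)$. Set $Y'=0$ off the event above. On that event,
$$Y_K\le Y'\le\Lambda_{r,s}(a/2,K+j+a). \tag{4.5}$$

Given $S$, the pair $(\mathbf 1_{\mathcal A_j},Y')$ depends on the independent arrow at $0$ and on the arrows in a set $U$. This set consists of the vertices outside $\gamma$ that lie in $B(0,\sqrt j)$ or in the tube. Put $O=B_2\setminus B_1$. By (2.5), $\mu(U,O)\le CQ^{-2}$. Lemma 2.3 allows us to add $O$ to the root set at this cost.

After this change, the arrows inside $B_1$ and outside $B_2$ are conditionally independent. The law of the former depends only on $S[0,t]$. The law of the latter, seen from $S_t$, depends only on the increments after time $t$. Thus $(\mathbf 1_{\mathcal A_j},Y')$ is within $C\delta$ in total variation of an independent pair.

By Lemma 2.4, the events $\mathcal A_j$ and $\{D\ge s\}$ differ by an event of probability at most $\delta$. Using (4.5) and then (4.1), we get
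$$\mathbb P(\mathcal A_j)\,\mathbb E[Y_K\wedge u]\le\mathbb E[\Lambda_{r,s}(a/2,K+j+a);D\ge s]+C\delta u\le K+j+a+C\delta u.$$
Divide by $\mathbb P(\mathcal A_j)=(1+o(1))q$. ∎

## 5 Convergence of the clock

**Proposition 5.1 (Law of large numbers).** *As $n\to\infty$, $L_nH_n/(\alpha n)\to1$ in $L^1$.*

Write $f(K)=N_K/K\ge1$ for the time spent per ray edge.

### 5.1 Sampling the walk at escapes

The next lemma bounds the states seen at escapes by the stationary law. It plays the role of the domination of sampled rays in [Liu26, Lemma 5.3].

**Lemma 5.2.** *Let $1\le j\le K\le d$, let $F\ge0$ be a function of the state, and let $\eta>0$. Put $\mathcal L=\mathcal L(j,d+j)$. Outside an event of probability at most $\eta$, either $\mathcal L$ is empty, or there is $i\in\mathcal L$ such that $\omega'=\omega_{-N_i}$ satisfies*
$$F(\omega')\le\frac{N_j}{\eta|\mathcal L|}\,\mathbb E[F;D\ge d]. \tag{5.1}$$
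*Suppose also that the event of Lemma 2.6 holds at a scale $K'\ge2K$, and that $r'\ge2\sqrt{K'}\log^3K'$ and $s\ge K'\log^8K'$. Then*
$$N_K\le N_j+K+\Lambda_{r',s}(0,K)(\omega'). \tag{5.2}$$

*Proof.* Let $i\in\mathcal L$. At time $-N_i$ the walker is at $\gamma_i$, and the arrow there points to $y_i$. At time $0$, the path from $y_i$ to the ray avoids $\mathfrak B_{i+1}$. By Lemma 2.5, its arrows were the same at time $-N_i$. Hence $D(\omega_{-N_i})\ge d$, and
$$\sum_{i\in\mathcal L}F(\omega_{-N_i})\le\sum_{t=1}^{N_j}(F\mathbf 1_{\{D\ge d\}})(\omega_{-t}).$$
By the maximal ergodic theorem, the right side is at most $N_j\mathbb E[F;D\ge d]/\eta$, except with probability $\eta$. The smallest term on the left satisfies (5.1).

For (5.2), use $N_K\le N_i+N_K(\omega')$ and apply Lemma 4.2(c) to $\omega'$. ∎

### 5.2 A rough bound

**Lemma 5.3.** *Almost surely, $f(K)\le\exp((\log\log K)^7)$ for all large $K$.*

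*Proof.* Fix a large $j_1$ and set
$$u_k=\log\log j_k,\qquad \varepsilon_k=u_k^{-4},\qquad j_{k+1}=j_k^{1+\varepsilon_k}.$$
Since $u_{k+1}-u_k\asymp u_k^{-4}$, we have $u_k\asymp k^{1/5}$.

Write $j=j_k$ and take $d=s=j^{1+2\varepsilon_k}$. Use Proposition 3.1 with $\varepsilon=3\varepsilon_k$, and Lemma 2.6 at scale $2j_{k+1}$. Apply Lemma 5.2 with $F=\Lambda_{\infty,s}(0,K)$ and $\eta=(\log j)^{-2}$. We do so for $K=j_{k+1}$ and for each power of two in $[j,j_{k+1}]$, which makes at most $\log j$ values.

By (4.1), all these values satisfy
$$N_K\le N_j+K+CK(\log j)^{8/3}f(j),$$
except with probability $C\varepsilon_k^{4/3}+C(\log j)^{-1/3}$. Monotonicity of $N$ then gives $f(K)\le(\log j)^3f(j)$ on the whole interval $[j_k,j_{k+1}]$.

The exceptional probabilities are $O(k^{-16/15})$, so almost surely only finitely many of the exceptional events occur. For $K\in[j_k,j_{k+1}]$, we conclude that
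$$\log f(K)\le O(1)+3\sum_{l\le k}u_l\le O(1)+Cu_k^6,$$
where the $O(1)$ term is random and finite. ∎

### 5.3 The sharp upper bound

**Lemma 5.4.** *There are deterministic $K_*=K_*(n)\in[ne^{-2\lambda^{5/6}},ne^{-\lambda^{5/6}}]$ such that, for all fixed $x,z>0$,*
$$\limsup_{n\to\infty}\mathbb E\Big[\frac{qN_{\lceil xK_*\rceil}}{K_*}\wedge z\Big]\le x.$$

*Proof.* Put $J=\lceil(\log\lambda)^7\rceil$. The interval $I=(\sqrt{K_*}Q^{-6J},\sqrt{K_*}Q^2]$ has logarithmic length $O((\log\lambda)^8)$. The permitted range of $K_*$ gives at least $c\lambda^{5/6}(\log\lambda)^{-8}$ disjoint intervals of this form. Since $\theta_n$ has mass at most one, we can choose $K_*$ with
$$\theta_n(I)\le C\lambda^{-5/6}(\log\lambda)^8. \tag{5.3}$$
Define $K_k=xK_*Q^{-10(J-k)}$ for $0\le k\le J$.

*Step 1: one change of scale.* Let $K=K_k$ with $k\ge1$, and use the parameters (4.3), so that $j=K_{k-1}$. Put $r'=Q\sqrt K$. For large $n$ we have $(r,r']\subset I$.

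Apply Lemma 5.2 with $d=n$, $\eta=\lambda^{-1/24}$ and
$$F=\Lambda_{r',s}(0,K)-\Lambda_{r,s}(a,K).$$
By (4.2) and (5.3), $\mathbb E[F;D\ge n]\le CK\lambda^{-5/6}(\log\lambda)^8$. Proposition 3.1, with $\varepsilon=4\lambda^{-1/6}$, gives $|\mathcal L|\ge cj\lambda^{-2/3}$. We also require (4.4), and the events of Lemma 2.6 at scales $2K$ and $j+1$.

Except with probability $C\lambda^{-1/24}$, all these events hold. The sampled state $\omega'=\omega_{-N_i}$ then satisfies (5.2) and
$$F(\omega')\le C\lambda^{-1/8}(\log\lambda)^8Kf(j).$$

The configurations at times $-N_i$ and $0$ differ only in $\mathfrak B_{j+1}$. This set lies in the ball of (4.4), so it avoids the tube. Lemma 4.2(a) gives
$$\Lambda_{r,s}(a,K)(\omega')=\Lambda_{r,s}(a+i,K+i)(\omega)\le Y_K.$$
Substituting into (5.2), we obtain for large $n$
$$f(K_k)\le\lambda^{-1/9}f(K_{k-1})+1+Y_{K_k}/K_k. \tag{5.4}$$

*Step 2: iteration.* By Proposition 4.3 and Markov's inequality, $Y_{K_k}/K_k\le\lambda^{1/20}/q$ except with probability $C\lambda^{-1/20}$. By Lemma 5.3, $f(K_0)\le e^J$ with probability tending to one. Since $J\lambda^{-1/24}\to0$, these bounds and (5.4) hold simultaneously for all $k$, with probability tending to one.

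Iterating (5.4) gives $f(K_{J-1})\le3\lambda^{1/20}/q$. One further application gives
$$N_{K_J}\le Y_{K_J}+K_J+3\lambda^{1/20-1/9}K_J/q=Y_{K_J}+o(K_*/q).$$
Now apply Proposition 4.3 with $u=zK_*/q$. ∎

### 5.4 Proof of the law of large numbers and of the main theorems

*Proof of Proposition 5.1.* Set
$$g(x)=qN_{\lceil xK_*\rceil}/K_*,\qquad \bar g(y)=H_{\lfloor yK_*/q\rfloor}/K_*.$$
Then $g(x)\le y$ if and only if $x\le\bar g(y)$. Computing the area of $[0,z]^2$ gives
$$\int_0^z(g(x)\wedge z)\,dx+\int_0^z(\bar g(y)\wedge z)\,dy=z^2.$$
By Lemma 5.4, the first integral has mean at most $z^2/2+o(1)$. By Lemma 2.7, $\mathbb E\int_0^z\bar g(y)\,dy\to z^2/2$. It follows that
$$\mathbb E\int_0^z(\bar g(y)-z)_+\,dy\to0.$$
Since $\bar g$ is nondecreasing, $\mathbb E(\bar g(1)-z)_+\to0$ for every $z>1$. As $\mathbb E\bar g(1)\to1$, we get $\bar g(1)\to1$ in $L^1$.

Thus $H_m/(qm)\to1$ in $L^1$ for $m=K_*/q=o(n)$. A step that survives until time $0$ also survives until the end of its own block of $m$ steps. Hence
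$$H_n\le\sum_{0\le i<\lceil n/m\rceil}H_m\circ\Theta^{-im},$$
and stationarity gives $\mathbb E(H_n/(qn)-1)_+\to0$. Since $\mathbb EH_n\sim qn$, the proposition follows. ∎

*Proof of Theorem 1.2.* The first assertion is Proposition 5.1. For the second, note that $\gamma^{-t}$ consists of $\gamma[H_t,\infty)$ together with an initial piece that is erased by time $0$. This piece joins $X_{-t}$ to $\gamma_{H_t}$. Put $k_0=n\lambda^{-7/6}$.

*Step 1: the erased pieces are short.* Suppose that the piece has more than $2k_0$ edges for some $t\le n$. Then at least $k_0$ steps of lifetime at least $k_0$ are erased during $(-n,0]$.

Since $\mathbb E[\ell;D=0]=1$, a cycle of length at least $n\lambda$ is erased in this period with probability at most $1/\lambda$. By (2.8) and stationarity, the expected number of such steps erased in shorter cycles is at most $Cn\lambda^{-4/3}\log\lambda=o(k_0)$. So, with probability tending to one, all the pieces have at most $2k_0$ edges.

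*Step 2: short pieces have small diameter.* Fix $\varepsilon>0$ and put $r_k=c\varepsilon\sqrt n\,(k/k_0)^{1/4}$, with $c$ small. Suppose that $\operatorname{diam}\gamma^{-t}[0,2k_0]\ge\varepsilon\sqrt n$ for some $t\le n$. Then $\operatorname{diam}\gamma^{-t}[k,2k]\ge r_k$ for some power of two $k\le2k_0$.

By Proposition 5.1, $H_{2n}-H_n>2k_0$ with probability tending to one. On this event, the first $2k_0$ edges of $\gamma^{-t}$ were added after time $-2n$. At each of the $k$ times when one of the first $k$ edges was added, the first $2k$ edges of the current ray contained $\gamma^{-t}[k,2k]$. There are thus at least $k$ times $u\in[-2n,0]$ with $\operatorname{diam}\gamma^u[0,2k]\ge r_k$.

Markov's inequality and Lemma 2.2 bound the probability of this by
$$C\sum_k\frac nk\exp\Big(-\frac{cr_k^2}{k\lambda}\Big)\le C\lambda^{7/6}\sum_k\frac{k_0}k\exp\big(-c\varepsilon^2\lambda^{1/6}(k_0/k)^{1/2}\big),$$
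where $k$ runs over powers of two up to $2k_0$. The right side tends to zero. ∎

*Proof of Theorem 1.1.* By (F1), monotonicity of $\sigma$ and Donsker's theorem,
$$\big(n^{-1/2}\gamma_{\lfloor qnt\rfloor}\big)_{t\ge0}\Longrightarrow B.$$
Proposition 5.1 and monotonicity of $H$ give $\sup_{t\le1}|H_{\lfloor nt\rfloor}/(qn)-t|\to0$ in probability. Together with Theorem 1.2, this yields
$$\big(n^{-1/2}X_{-\lfloor nt\rfloor}\big)_{0\le t\le1}\Longrightarrow(B_t)_{0\le t\le1}.$$
By stationarity, $(X_k)_{0\le k\le n}$ has the law of $(X_{k-n}-X_{-n})_{0\le k\le n}$. Its scaling limit is therefore $(B_{1-t}-B_1)_{0\le t\le1}$, which is again Brownian motion with covariance $I_4/4$. Replacing $n$ by an integer multiple gives the convergence on every bounded time interval. ∎
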